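\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb Z_{\ge0}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\bB}{\mathbf B}
\newcommand{\bb}{\mathbf b}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\supp}{supp}

\title{The Davenport constant up to a constant factor,\\ and the additive basis conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Davenport constant of every finite abelian group is within an absolute constant factor of the classical lower bound $D^*(G)$. We also prove that $D(C_n^r)=(1+o(1))rn$ as $n\to\infty$, uniformly in $r$. The same argument proves the additive basis conjecture of Jaeger, Linial, Payan and Tarsi, for all moduli and with an asymptotically optimal constant. The proofs rest on a new criterion for the subset sums of a sequence to cover a group, which we derive from Nadel's vanishing theorem on $(\PP^1)^m$.
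\end{abstract}

\section{Introduction}

Let $G=C_{n_1}\oplus\dots\oplus C_{n_r}$ with $1<n_1\mid\dots\mid n_r$ and $r\ge1$. The \emph{Davenport constant} $D(G)$ is the least $\ell$ such that every sequence of $\ell$ elements of $G$ has a nonempty subsequence with sum zero. If the chosen terms are to be multiplied by weights from a set $A$, one obtains the weighted constant $D_A(G)$. Repeating the $i$th generator $n_i-1$ times shows that
\[
D(G)\ge D^*(G):=1+d^*(G),\qquad d^*(G):=\sum_{i=1}^r(n_i-1).
\]
Balachandran and Mazumdar \cite{BM} ask how small and how large $D_A(G)$ can be for a weight set of given size. For $|A|=1$ the maximum is $D(G)$, and even its order of magnitude has been unknown. We determine it.

\subsection*{Previous results}

One has $D(G)=D^*(G)$ for $p$-groups and in rank at most two \cite{Ol}, but not in general. Wang \cite{Wa} recently gave infinitely many groups of rank five with $D(G)\ge\frac{17}{16}D^*(G)$. The best general upper bounds known to me are
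\[
D(G)\le n_r\Bigl(1+\log\frac{|G|}{n_r}\Bigr)\qquad\text{and}\qquad D(G)\le\frac{16}5\,r\,n_r,
\]
due to van Emde Boas and Kruyswijk \cite{EK} and to Wang \cite{Wa}. Both can be quadratic in $D^*(G)$, as for $G=C_2^N\oplus C_{2N}$.

Van Emde Boas and Kruyswijk conjectured that $D(C_n^r)=r(n-1)+1$. Girard \cite{Gi} proved $D(C_n^r)\sim rn$ for fixed $r$. Gao, Geroldinger, Wang and Zeng \cite{GGWZ} proved the conjecture for $n$ large in terms of $r$, and disproved it for large $r$ whenever $n$ is not a prime power. The best bound uniform in $r$ is Wang's $\frac{16}5rn$. Han and Zhang obtained $4.86\,rn$ (\cite{HZ}, as quoted in \cite{Ni}).

A sequence is an \emph{additive basis} of $G$ if every element of $G$ is the sum of a subsequence. Jaeger, Linial, Payan and Tarsi \cite{JLPT} conjectured that for each prime $p$ there is $c(p)$, independent of $r$, such that the union with repetitions of any $c(p)$ bases of $\mathbb F_p^r$ is an additive basis. Alon, Linial and Meshulam \cite{ALM} showed that $(p-1)\log r+p-2$ bases suffice. Lev, Muzychuk and Pinchasi \cite{LMP} showed that more than $2n\log\log_2|G|$ generating sets suffice in a group of exponent $n$. Nagy, Pach and Tomon \cite{NPT} proved a weak form of the conjecture, and a preprint of Yu \cite{Yu} treats $p=3$.

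\subsection*{New results}

Put $C=2\cdot10^8$ and $\varepsilon_n=8\log\log n/\log n$. The constants are not optimized.

\begin{thm}\label{t1}
Every nontrivial finite abelian group satisfies $d^*(G)<D(G)\le C\,d^*(G)$.
\end{thm}

\begin{thm}\label{t2}
There is an absolute constant $n_0$ such that, if $n\ge n_0$, $G\neq0$ and $nG=0$, then
\[
D(G)\le(1+\varepsilon_n)\,n\log_n|G|.
\]
In particular $r(n-1)<D(C_n^r)\le(1+\varepsilon_n)rn$ for all $r\ge1$.
\end{thm}

\begin{thm}\label{t3}
A sequence in $G$ is an additive basis under either of the following conditions.
\begin{enumerate}
\item[(i)] For every proper subgroup $K$, at least $C\,d^*(G/K)$ terms lie outside $K$.
\item[(ii)] $nG=0$ with $n\ge n_0$, and for every proper subgroup $K$, at least $(1+\varepsilon_n)\,n\log_n[G:K]$ terms lie outside $K$.
\end{enumerate}
\end{thm}

\begin{cor}[Additive basis conjecture]\label{c4}
If $nG=0$, the union with repetitions of any $C(n-1)$ generating sets of $G$ is an additive basis. For $n\ge n_0$, any $\lceil(1+\varepsilon_n)n\rceil$ generating sets suffice.
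\end{cor}

Copies of a single basis of $C_n^r$ show that $n-1$ sets are needed. Thus the optimal constant in the conjecture is $c(p)=(1+o(1))p$. Section~\ref{s7} returns to weighted Davenport constants.

\subsection*{Method}

Suppose $g_1,\dots,g_m$ generate $G$. They form an additive basis exactly when multilinear polynomials interpolate arbitrary values at the points $(\chi(g_1),\dots,\chi(g_m))$, $\chi\in\widehat G$. By Nadel vanishing, it suffices to construct an invariant divisor of degree less than $3$ in each variable that has a point as a log canonical centre. We choose a divisor by a variational principle. If its centre has positive dimension, the algebraic matroid of the centre satisfies a family of inequalities (Proposition~\ref{crit}). We then show combinatorially that these inequalities are inconsistent on a suitable subsequence.

Creating an isolated singularity and applying a vanishing theorem is a classical method of birational geometry. Our functional is a finite-level form of the $H$-invariant of K-stability (see \cite{HL}), built from weighted versions of the basis-type divisors of \cite{FO}. Lemma~\ref{add} follows an idea of Xu and Zhuang \cite{XZ}, and the counting of leading exponents is Okounkov's. As I recall it, optimizing an exponential average of vanishing orders to force a point centre is also the strategy of the recent proof of Fujita's freeness conjecture \cite{OAI}. No result of these works is used. The geometric inputs are the standard facts (F1)--(F4) in Section~\ref{tools}.

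\section{A covering criterion}

We identify a sequence $(g_i)_{i\in T}$ with its finite index set. For $U\subseteq T$, let $\gen U$ be the subgroup generated by the $g_i$ with $i\in U$. Call $U$ \emph{full} if its subset sums, including the empty sum, exhaust $\gen U$. Let $o(i\mid U)$ be the order of $g_i$ modulo $\gen U$. For a set function $f$ write $f(i\mid U)=f(U\cup\{i\})-f(U)$.

Suppose $T$ carries a linear order and a matroid with rank function $\rho$. Put $U_{<i}=\{j\in U:j<i\}$ and
\[
I(U)=\{i\in U:\rho(i\mid U_{<i})=1\},\qquad q(U)=\prod_{i\in I(U)}o(i\mid U_{<i}).
\]
Thus $I(U)$ is the greedy basis of $U$.

\begin{prop}\label{crit}
Let $nG=0$, and let $T$ be a sequence in $G$ that is not full. Let $\bB_0=T$, and let $\bB_1,\dots,\bB_J$ be random subsets of $T$. Suppose $W_0,\dots,W_J>0$ and $0\le c<1$ satisfy
\begin{equation}\label{budget}
cn+\sum_{j=0}^JW_j\Pr(i\in\bB_j)<3\qquad\text{for all }i\in T.
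\end{equation}
Then there is a matroid on $T$, with rank function $\rho$ and set of loops $L$, such that $\rho(T)>0$ and the following hold.
\begin{enumerate}
\item[(A)] For every $F\subseteq T$, every $j$, every $\tau>0$ and every linear order on $T$,
\[
\rho(F)\ge\frac{W_j}\tau\,\E\bigl[\rho(\bB_j\cap F)\log\tau-\log q(\bB_j\cap F)\bigr].
\]
\item[(B)] For every $\delta\in(0,1]$,
\[
\rho(T)\ge W_0\Bigl(\frac{1-\delta}2\rho(T)-\frac1\delta\log[\gen T:\gen L]\Bigr).
\]
\item[(C)] For every $F\subseteq T$, we have $\rho(F)\ge c\,|F\setminus L|$.
\end{enumerate}
\end{prop}

\section{Proof of the criterion}

We may assume $T=\{1,\dots,m\}$ and $G=\gen T$. Put $w_B=\sum_jW_j\Pr(\bB_j=B)$ for $B\subseteq T$. Let $X=(\C^*)^m$, with coordinates $z_i$ and identity $\one$. The group $\widehat G$ acts freely on $X$ by $z_i\mapsto\chi(g_i)z_i$. A monomial $z^a$ is invariant exactly when $\sum a_ig_i=0$.

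\subsection{Tools}\label{tools}

By a \emph{valuation} we mean a quasi-monomial valuation with a centre on $X$; the trivial valuation is allowed. Centres are regarded as closed subvarieties. Write $A(v)$ for the log discrepancy, and $\Val$ for the set of valuations whose centre contains $\one$.

An effective $\mathbb R$-divisor $\Delta$ is \emph{lc at $\one$} if $v(\Delta)\le A(v)$ for all $v\in\Val$. It is \emph{klt at $\one$} if the inequality is strict for nontrivial $v$. Both conditions can be tested on the finitely many divisors of a log resolution. Being klt at $\one$ means that the multiplier ideal $\mathcal J(\Delta)$ is trivial near $\one$. The same applies to formal powers of ideals. We use the following facts.

\begin{enumerate}
\item[(F1)] \emph{Retraction} \cite[\S\S3--5]{JM}. Let $\pi:Y\to X$ be a log resolution, with simple normal crossing divisor $\sum E_l$ containing the exceptional locus. For each valuation $v$ there is a valuation $v'$, monomial at the generic point of a stratum, with $v'(E_l)=v(E_l)$ for all $l$. Its centre contains that of $v$, and $A(v')=\sum_l v(E_l)A(\ord_{E_l})\le A(v)$. For any valuation that is monomial in local coordinates on $Y$, the log discrepancy is the sum of the weights plus the value on $K_{Y/X}$.

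\item[(F2)] \emph{Summation formula} \cite{Ta,JoM}. For nonzero regular functions $f_1,\dots,f_N$ and $t>0$,
\[
\mathcal J\bigl((f_1,\dots,f_N)^t\bigr)=\sum_{t_l\ge0,\ \sum t_l=t}\mathcal J\Bigl(\sum_lt_l\dv f_l\Bigr).
\]

\item[(F3)] \emph{Semicontinuity} (\cite[\S9.5.D]{La}, \cite{Mu}). Let nonzero polynomials $f_l$ vary in an algebraic family, and fix $c_l\ge0$. The set of parameters for which $\sum c_l\dv f_l$ is klt at $\one$ is Zariski open. (Real coefficients reduce to rational ones by increasing them slightly.)

\item[(F4)] \emph{Nadel vanishing} \cite[\S9.4]{La}. On a smooth complex projective variety $\overline X$, let $\mathfrak b\ne0$ be an ideal sheaf and $M,M'$ divisors. If $\mathfrak b\otimes\mathcal O(M)$ is globally generated, $t>0$ is rational and $M'-tM$ is ample, then $H^1(\overline X,\mathcal O(K_{\overline X}+M')\otimes\mathcal J(\mathfrak b^t))=0$.
\end{enumerate}

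\begin{lem}\label{add}
Let $v,v'\in\Val$, let $f_1,\dots,f_N$ be nonzero regular functions on $X$, and let $\eta>0$. There is $v''\in\Val$ with $A(v'')\le A(v)+A(v')$ and $v''(f_l)\ge v(f_l)+v'(f_l)-\eta$ for all $l$.
\end{lem}

\begin{proof}
Discard the $f_l$ with $v(f_l)+v'(f_l)=0$. If none remain, take $v''$ trivial. Otherwise $\alpha=A(v)+A(v')>0$. Choose positive rationals $a_l\le v(f_l)+v'(f_l)$ within $\eta$ of this bound. Choose a positive integer $M$ with all $M/a_l$ integral, and let $\mathfrak c$ be the ideal generated by the $f_l^{M/a_l}$.

If $t_l\ge0$ and $\sum t_l=\alpha/M$, the divisor $\Delta=\sum t_l(M/a_l)\dv f_l$ satisfies $v(\Delta)+v'(\Delta)\ge\alpha$. So it is not klt at $\one$. By (F2), $\mathcal J(\mathfrak c^{\alpha/M})$ vanishes at $\one$. Hence some divisorial $v''\in\Val$ satisfies $(\alpha/M)v''(\mathfrak c)\ge A(v'')$. Rescale it so that $A(v'')=\alpha$. Then $v''(\mathfrak c)\ge M$, so $v''(f_l)\ge a_l$.
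\end{proof}

\subsection{An extremal valuation}

Let $k$ be a positive multiple of $n$. At the end $k$ will tend to infinity through factorials. For $B\subseteq T$, let $V_B$ be the span of the invariant monomials in the variables $z_i$, $i\in B$, with all exponents in $[0,k)$. Let $\bb=(b_{Bl})$ denote a choice of an ordered basis of each $V_B$. Put $\Delta_0=c\sum_i\dv(z_i^n-1)$, and for $v\in\Val$ define
\[
\Phi(\bb,v)=-\sum_Bw_B\log\sum_le^{-v(b_{Bl})/k}+v(\Delta_0)-A(v).
\]
For a family $p=(p_{Bl})$ of probability vectors, one for each $B$, put
\[
\Delta(\bb,p)=\Delta_0+\frac1k\sum_{B,l}w_Bp_{Bl}\dv b_{Bl},\qquad
H(p)=\sum_{B,l}w_Bp_{Bl}\log p_{Bl}.
\]
By Jensen's inequality,
\begin{equation}\label{gibbs}
\Phi(\bb,v)\le H(p)+v(\Delta(\bb,p))-A(v),
\end{equation}
with equality for the \emph{Gibbs weights} $p_{Bl}\propto e^{-v(b_{Bl})/k}$.

\begin{lem}\label{max}
The function $\Phi$ attains its maximum at a pair $(\bb,v)$ with $v$ monomial on a log resolution. For the Gibbs weights $p$ of this pair, $\Delta=\Delta(\bb,p)$ is lc at $\one$ and $v(\Delta)=A(v)$.
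\end{lem}

\begin{proof}
First fix $\bb$, and take a log resolution of all the $\dv b_{Bl}$ and $\dv(z_i^n-1)$. By (F1) it suffices to maximize over the monomial valuations in $\Val$, which form finitely many closed cones. Since $1\in V_B$, some $b_{Bl}$ is nonzero at $\one$ for each $B$. Also $v(\Delta_0)\le cA(v)$, because $\sum_i\dv(z_i^n-1)$ is reduced with normal crossings. Hence $\Phi(\bb,v)\le-(1-c)A(v)$, and the maximum $M(\bb)=\max_v\Phi(\bb,v)$ exists.

Let $v$ attain it, with Gibbs weights $p$, and put $\Delta=\Delta(\bb,p)$. The quantity $\Phi+A$ is a smooth nondecreasing function of the numbers $v(b_{Bl})$ and $v(z_i^n-1)$. Given $v'\in\Val$ and $\epsilon>0$, apply Lemma~\ref{add} to $v$ and $\epsilon v'$, and let $\eta\to0$. It follows that the expression defining $\Phi$, evaluated at the values $v+\epsilon v'$ and the discrepancy $A(v)+\epsilon A(v')$, is at most $M(\bb)$. Differentiating at $\epsilon=0$ gives $v'(\Delta)\le A(v')$. So $\Delta$ is lc at $\one$. Differentiating $\Phi(\bb,tv)$ at $t=1$ gives $v(\Delta)=A(v)$.

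It remains to maximize over $\bb$. The last paragraph and \eqref{gibbs} give
\[
M(\bb)=\min\{H(p):\Delta(\bb,p)\text{ is lc at }\one\}
=\inf\{H(p):\Delta(\bb,p)\text{ is klt at }\one\}.
\]
For the second equality, mix $p$ with a small multiple of weights supported on basis elements that are nonzero at $\one$, and use that $\Delta_0$ is klt. By (F3), each set $\{\bb:M(\bb)<t\}$ is a union of Zariski open sets. The sets $\{M\ge t\}$ with $t<\sup M$ are therefore closed, nonempty and nested. The variety of bases is Noetherian, so they have a common point.
\end{proof}

Fix such a maximizing pair. Then $v$ is monomial, with positive weights, at the generic point of a stratum $E$ of a log resolution $\pi:Y\to X$. If $v$ is trivial, then $E=Y$. Let $Z=\pi(E)$ be the centre of $v$.

\begin{lem}\label{point}
$\dim Z>0$.
\end{lem}

\begin{proof}
Suppose $Z=\{\one\}$. Write $\Delta=\sum c_l\dv f_l$ with $c_l>0$, where the $f_l$ are among the invariant polynomials $b_{Bl}$ and $z_i^n-1$. By \eqref{budget} there is a rational $\eta>0$ with
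\[
\sum_lc_l\deg_{z_i}f_l+\eta n<3\qquad\text{for all }i.
\]
Let $\mathfrak a=(z_1^n-1,\dots,z_m^n-1)$. It has finitely many zeros, and $v(\mathfrak a)>0$. Choose rationals $0<c_l'<c_l$ so close to $c_l$ that $\Delta'=\sum c_l'\dv f_l$ satisfies $v(\Delta')+\eta v(\mathfrak a)>A(v)$. Since $\Delta$ is lc at $\one$, the divisor $\Delta'$ is klt near $\one$.

Choose a positive integer $N$ with $N\eta$ and all $Nc_l'$ integral. The natural generators of $\prod_lf_l^{Nc_l'}\cdot\mathfrak a^{N\eta}$ are sections of a line bundle $\mathcal O(e_1,\dots,e_m)$ on $\overline X=(\PP^1)^m$ with all $e_i<3N$. Let $\mathfrak b$ be their base ideal, and let $\mathcal J=\mathcal J(\mathfrak b^{1/N})$. Then $\one$ is an isolated zero of $\mathcal J$. By invariance, so is every point of the orbit $\widehat G\cdot\one$.

Since $K_{\overline X}=\mathcal O(-2,\dots,-2)$, fact (F4) gives $H^1(\overline X,\mathcal O(1,\dots,1)\otimes\mathcal J)=0$. So the multilinear polynomials take arbitrary values on the $|G|$ points of the orbit. The monomial $\prod_{i\in U}z_i$ restricts to the function $\chi\mapsto\chi(\sum_{i\in U}g_i)$. Hence there are $|G|$ distinct subset sums, and $T$ is full. This contradicts the hypothesis.
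\end{proof}

Let $\rho$ be the algebraic matroid of $Z$: that is, $\rho(U)$ is the transcendence degree of $\C(z_i|_Z:i\in U)$. Then $\rho(T)=\dim Z>0$, and $i$ is a loop exactly when $z_i=1$ on $Z$. There are finitely many matroids on $T$, so we may restrict $k$ to an infinite set of factorials on which $\rho$ is constant. It now suffices to prove (A)--(C) with errors that tend to $0$ as $k\to\infty$.

\subsection{Weighted dimension}

For a finite-dimensional space $V$ of regular functions, put
\[
\omega(V)=\int_0^\infty\dim\bigl(V/\{f\in V:v(f)>k\lambda\}\bigr)\,e^{-\lambda}\,d\lambda .
\]
Then $\omega(\C f)=e^{-v(f)/k}$, and multiplying $V$ by a Laurent monomial does not change $\omega(V)$. As a function of a finite spanning set, $\omega$ is an integral of linear rank functions. So it is monotone, submodular and subadditive. In particular
\begin{equation}\label{anybasis}
\omega(V_B)\le\sum_le^{-v(b_{Bl})/k}.
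\end{equation}

Given multiples $k_i\ge k$ of $n$, define $V_B(\mathbf k)$ like $V_B$, but with the exponent of $z_i$ in $[0,k_i)$. Then
\begin{equation}\label{growth}
\omega(V_B(\mathbf k))\le\omega(V_B)\prod_{i\in B}\frac{k_i}k .
\end{equation}
To see this, fix all sides of the box except the $i$th, and let $\mathcal M_j$ be its set of invariant monomials when that side is $jn$. For $j\ge1$, the sets $\mathcal M_j$ and $z_i^n\mathcal M_j$ have union $\mathcal M_{j+1}$ and intersection $z_i^n\mathcal M_{j-1}$. So $j\mapsto\omega(\operatorname{span}\mathcal M_j)$ is concave, and it vanishes at $0$. Enlarging one side at a time gives \eqref{growth}.

\subsection{The first variation and the proof of (C)}

Fix $F\subseteq T$, and put $d=\rho(F)$. Choose a general point $\xi\in E$, and put $\zeta=\pi(\xi)$. Here ``general'' means two things: every component of the normal crossing divisor through $\xi$ contains $E$; and for every independent set $I$, the differentials of the $z_i|_E$, $i\in I$, are linearly independent at $\xi$.

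Take local coordinates $(x,y,u)$ on $Y$ at $\xi$ as follows. The $y$'s define the components through $\xi$. The $d$ coordinates $x$ are the functions $z_i-\zeta_i$, with $i$ in a basis of $F$. The $u$'s complete the system. In these coordinates $v$ is monomial, with positive weights on $y$ and weight zero on $x$ and $u$. For $i\in F$, the function $z_i|_E$ is algebraic over $\C(x)$. Its $u$-derivatives therefore vanish, so it is a power series in $x$ alone.

Order the monomials in $(x,y,u)$ first by $v$-weight, then by degree in $x$, then by total degree, and then lexicographically. The \emph{leading exponent} of a nonzero power series is its least exponent. Leading exponents add under multiplication. For an exponent $\gamma$, write $v(\gamma)$ for its $v$-weight and $|\gamma|_x$ for its degree in $x$. If $\Gamma(V)$ is the set of leading exponents of $V\setminus\{0\}$, then $|\Gamma(V)|=\dim V$ and
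\begin{equation}\label{lead}
\omega(V)=\sum_{\gamma\in\Gamma(V)}e^{-v(\gamma)/k}.
\end{equation}
The definition of $\omega$ and this formula apply equally to spaces of power series.

When computing $\Gamma(V_B)$, we allow an invertible formal change of the variables $x$ among themselves, which may depend on $B$. Such a change does not affect the $v$-weight or the $x$-degree of the leading exponent of any series. Let $\E_B$ denote the average over $\Gamma(V_B)$ with weights proportional to $e^{-v(\gamma)/k}$, and put
\[
\mu_B=\tfrac1k\,\E_B|\gamma|_x\ \ge0.
\]

\begin{lem}\label{var}
$\displaystyle \rho(F)\ge c\,|F\setminus L|+\sum_Bw_B\mu_B$.
\end{lem}

\begin{proof}
Choose bases $\bb'$ of the $V_B$ with distinct leading exponents. By \eqref{anybasis} and \eqref{lead}, the pair $(\bb',v)$ also maximizes $\Phi$.

Let $v_\epsilon$ be obtained from $v$ by giving each $x$-coordinate weight $\epsilon$. Near $\xi$, the divisor $K_{Y/X}$ is defined by a monomial in $y$. So $A(v_\epsilon)=A(v)+d\epsilon$. The $v$-weights of monomials form a discrete set. Hence, for small $\epsilon>0$, a basis element with leading exponent $\gamma$ has value $v(\gamma)+\epsilon|\gamma|_x$.

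The centre of $v_\epsilon$ contains $\zeta$. We translate it to $\one$ by setting
\[
\tilde v(f)=v_\epsilon\bigl(f(\zeta^{-1}z)\bigr),\qquad\tilde b_{Bl}(z)=b'_{Bl}(\zeta z).
\]
Then $\tilde v\in\Val$ and $A(\tilde v)=A(v_\epsilon)$. Since $V_B$ is spanned by monomials, $\tilde\bb$ is again a choice of bases, and $\tilde v(\tilde b_{Bl})=v_\epsilon(b'_{Bl})$.

Next, $\tilde v(z_i^n-1)=v_\epsilon(z_i^n-\zeta_i^n)$. If $i\in L$, then $\zeta_i=1$, so this is at least $v(z_i^n-1)$. If $i\notin L$, then $v(z_i^n-1)=0$. If $i\in F\setminus L$, then $(z_i^n-\zeta_i^n)|_E$ is a series in $x$ without constant term, so the new value is at least $\epsilon$ for small $\epsilon$. Therefore
\[
0\ge\Phi(\tilde\bb,\tilde v)-\Phi(\bb',v)\ge\epsilon\Bigl(\sum_Bw_B\mu_B+c|F\setminus L|-d\Bigr)+O(\epsilon^2).\qedhere
\]
\end{proof}

This proves (C). For (A) and (B) we need lower bounds on $\mu_B$.

\subsection{Proof of (A)}

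Fix a linear order on $T$ and a set $B$. Put $U=B\cap F$, $I=I(U)$, $h=|I|$, $q=q(U)$ and $o_i=o(i\mid U_{<i})$. Change the $x$-variables so that $x_1,\dots,x_h$ are the series $z_i|_E-\zeta_i$, $i\in I$. Then every $z_i|_E$ with $i\in U$ is a series in $x_1,\dots,x_h$ alone.

For a positive multiple $t$ of $n$, let $P_t$ be the span of the invariant monomials $z^a$, $a\in\N^U$, with $a_i<t$ for $i\in I$ and $a_i<o_i$ for $i\in U\setminus I$. To count them, choose the exponents from last to first, keeping
\[
\sum_{j\in U,\ j\ge i}a_jg_j\in\gen{U_{<i}}.
\]
At each step this condition prescribes exactly one residue of $a_i$ modulo $o_i$. So $\dim P_t=t^h/q$, and for $i\notin I$ the exponent $a_i$ is determined by the later exponents.

These monomials are linearly independent on $Z$. Otherwise take a relation with the fewest terms; it has at least two. Let $i$ be the last index at which its exponent vectors are not all equal. Then $i\in I$, so $z_i|_Z$ is transcendental over $\C(z_j|_Z:j\in U_{<i})$. Cancel the common factor in the later variables and collect powers of $z_i$. This gives a shorter relation, a contradiction.

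Thus each nonzero element of $P_t$ restricts on $E$ to a nonzero series in $x_1,\dots,x_h$. Consequently $\Gamma(P_t)$ consists of $t^h/q$ exponents that involve only $x_1,\dots,x_h$.

Partition $\Gamma(V_B)$ into \emph{fibres} by fixing the exponents of all variables other than $x_1,\dots,x_h$. The weight $e^{-v(\gamma)/k}$ is constant on each fibre. Let $\omega_0$ be the sum of these weights, taken once for each nonempty fibre. We have $P_tV_B\subseteq V_B(\mathbf k)$, where $k_i=k+t$ on $I$ and $k_i=k+n$ elsewhere. Hence $\Gamma(V_B(\mathbf k))\supseteq\Gamma(P_t)+\Gamma(V_B)$, and \eqref{growth} gives
\[
\omega_0\,t^h/q\le(1+t/k)^h(1+n/k)^m\,\omega(V_B).
\]
Letting $t\to\infty$ yields $\omega_0\le qk^{-h}(1+n/k)^m\omega(V_B)$.

Now apply Jensen's inequality, and sum a geometric series over each fibre:
\[
e^{-\tau\mu_B}\le\E_Be^{-\tau|\gamma|_x/k}
\le\frac{\omega_0}{\omega(V_B)}\,(1-e^{-\tau/k})^{-h}
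\le q\Bigl(\frac1k+\frac1\tau\Bigr)^h\Bigl(1+\frac nk\Bigr)^m.
\]
So $\mu_B\ge(h\log\tau-\log q)/\tau-o(1)$. Since $w_B\ge W_j\Pr(\bB_j=B)$ and $\mu_B\ge0$, Lemma~\ref{var} gives (A).

\subsection{Proof of (B)}

This part is needed only for the bounds involving $\varepsilon_n$. By continuity we may take $\delta$ rational, so that $t=\delta k$ is a multiple of $n$ for large $k$. Take $F=B=T$, and keep the coordinates $x_i=z_i-\zeta_i$, where $i$ runs over a basis $I$ of the matroid. Put $d=|I|$ and $q=[G:\gen L]$.

Let $\ini(f)$ be the part of lowest $v$-weight of a series $f$, and let $\ini(V)$ be the span of the $\ini(f)$ with $f\in V$. Then $\Gamma(\ini V)=\Gamma(V)$, and $\ini$ is multiplicative. Also $\ini(z_i)=\zeta_i+x_i$ for $i\in I$, and $\ini(z_i)=1$ for $i\in L$. Consider
\[
\mathcal V=\sum_{a\in\{0,\dots,t\}^I}\ini(z^aV_T)=\sum_{a\in\{0,\dots,t\}^I}x^a\ini(V_T).
\]

Divide the vectors $a$ into at most $q$ classes according to $\sum a_ig_i$ modulo $\gen L$. For each class fix $a'\in\{0,\dots,n-1\}^I$ with the opposite sum modulo $\gen L$. For each $a$ in the class there is $a''\in\{0,\dots,n-1\}^L$ such that $z^{a+a'+a''}$ is invariant. Hence
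\[
\ini(z^aV_T)=\ini(z^{a+a''}V_T)\subseteq\ini\bigl(z^{-a'}V_T(\mathbf k)\bigr),
\]
where $k_i=k+t+n$ on $I$ and $k_i=k+n$ elsewhere. Subadditivity and \eqref{growth} give
\begin{equation}\label{upper}
\omega(\mathcal V)\le q(1+\delta)^d(1+n/k)^m\omega(V_T).
\end{equation}

For a lower bound, define $\phi$ on $[0,\infty)$ by $\phi(0)=0$ and $\phi'(\lambda)=1+2\delta\max(0,1-\lambda/k)$. Then $0\le\phi(\lambda)-\lambda\le t$, and Bernoulli's inequality gives $\phi'(\lambda)\ge(1+2\delta)^{1-\lambda/k}$. For finite $\Gamma\subseteq\N^d$, applying $\phi$ in each coordinate maps $\Gamma+[0,1)^d$ injectively into $\Gamma+[0,t+1)^d$. Comparing volumes,
\[
\bigl|\Gamma+\{0,\dots,t\}^d\bigr|\ge\sum_{a\in\Gamma}(1+2\delta)^{d-(|a|+d)/k}.
\]
The set $\Gamma(\mathcal V)$ contains $\Gamma(V_T)+\{0,\dots,t\}^d$, the addition being in the $x$-exponents. Apply the last inequality to each fibre of $\Gamma(V_T)$, sum with weights, and use Jensen's inequality. This gives
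\[
\omega(\mathcal V)\ge(1+2\delta)^{d-\mu_T-d/k}\,\omega(V_T).
\]
Combining this with \eqref{upper} and $\log(1+2\delta)\ge2\delta/(1+\delta)$, we obtain
\[
\mu_T\ge d-\frac{1+\delta}{2\delta}(d\delta+\log q)-o(1)\ge\frac{1-\delta}2\,d-\frac{\log q}\delta-o(1).
\]
Since $w_T\ge W_0$, Lemma~\ref{var} gives (B). This completes the proof of Proposition~\ref{crit}.\qed

\section{Three combinatorial lemmas}

Let $\psi$ be a real function on the subgroups of $G$ with $\psi(0)=0$, and write $\psi(U)=\psi(\gen U)$. Call a sequence $T$ \emph{$\psi$-robust} if
\[
\psi(T)-\psi(U)\le|T\setminus U|\qquad\text{for all }U\subseteq T.
\]

\begin{lem}\label{reduce}
Let $G\ne0$ and $a>0$. Suppose that $\psi(K')-\psi(K)\ge a$ whenever $K\subsetneq K'$, and that every $\psi$-robust sequence is full. Then every sequence of length at least $(1+1/a)\psi(G)$ has a nonempty full subsequence and a nonempty zero-sum subsequence. In particular $D(G)\le(1+2/a)\psi(G)$.
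\end{lem}

\begin{proof}
Take a minimal nonempty subsequence $T'$ with $|T'|\ge(1+1/a)\psi(T')$. If $U\subseteq T'$ and $\gen U\ne\gen{T'}$, minimality gives
\[
|T'\setminus U|\ge(1+1/a)\bigl(\psi(T')-\psi(U)\bigr)\ge\psi(T')-\psi(U)+1>1.
\]
So for any $j\in T'$, the sequence $T=T'\setminus\{j\}$ generates $\gen{T'}$ and is $\psi$-robust. Hence $T$ and $T'$ are full, and $-g_j$ is a subset sum of $T$. The last assertion follows by rounding up, since $\psi(G)\ge a$.
\end{proof}

For a linear order $\sigma$ on $T$ and a set function $f$, put $f^\sigma(i)=f(i\mid\{j:j<_\sigma i\})$. Vectors indexed by $T$, such as $f^\sigma$, are extended additively to subsets.

Call $f$ a \emph{polymatroid} if $f(\emptyset)=0$ and $f(i\mid U)$ is nonnegative and nonincreasing in $U$. In that case $f(U)\ge f^\sigma(U)$, with equality for $U=T$. Hence, for all $F\subseteq T$,
\begin{equation}\label{span}
f(T)-f(B\cap F)\le f^\sigma(T\setminus F)\qquad\text{whenever }B\supseteq\supp f^\sigma.
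\end{equation}

\begin{lem}\label{order}
If $T$ is $\psi$-robust, there is a random order $\sigma$ on $T$ with $\E\psi^\sigma(i)\le1$ for all $i$.
\end{lem}

\begin{proof}
By the minimax theorem, it suffices to find for each $y\in[0,\infty)^T$ an order with $\sum y_i\psi^\sigma(i)\le\sum y_i$. Order $T$ by increasing $y_i$. Then
\[
\sum_iy_i\psi^\sigma(i)=\int_0^\infty\bigl(\psi(T)-\psi(\{i:y_i\le\lambda\})\bigr)\,d\lambda\le\int_0^\infty|\{i:y_i>\lambda\}|\,d\lambda=\sum_iy_i.\qedhere
\]
\end{proof}

\begin{lem}\label{sample}
Let $\rho$ be a matroid rank function on $T$, let $\beta\in[0,\infty)^T$, and let $\theta>0$. Suppose $\rho(F)-\rho(U)\le\beta(F\setminus U)$ for all $U\subseteq F$. Let $R$ contain each $i$ independently with probability $\min(1,\theta\beta(i))$. Then $\E\rho(R\cap F)\ge\frac\theta{1+\theta}\rho(F)$.
\end{lem}

\begin{proof}
Let $U$ be the set of elements of $F$ spanned by $R\cap F$. Then
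\[
\rho(F)-\E\rho(R\cap F)\le\sum_{i\in F}\beta(i)\Pr(i\notin U).
\]
Terms with $\theta\beta(i)\ge1$ vanish. For the others, independence shows that $\theta\beta(i)\Pr(i\notin U)$ is at most the probability that $i$ lies in $R$ and is not spanned by $(R\cap F)\setminus\{i\}$. There are at most $\rho(R\cap F)$ such elements $i$. So the sum is at most $\E\rho(R\cap F)/\theta$.
\end{proof}

\section{Proof of Theorem \ref{t1}}\label{s5}

\subsection*{The potential}

Put $Q=1024$ and $\kappa=2\cdot10^7$. Refine $1\mid n_1\mid\dots\mid n_r$ to a divisor chain whose successive ratios are prime. For an integer $u\ge0$ with $Q^u<n_r$, let $a\le Q^u<a'$ be consecutive members of the chain. Write $Q^u=a^\theta(a')^{1-\theta}$ with $0<\theta\le1$. For a subgroup $K$ define
\[
f_u(K)=\theta\log|aK|+(1-\theta)\log|a'K|+\ell(aK),
\]
where $\ell$ is the composition length. For $Q^u\ge n_r$, put $f_u=0$. Write $f_u(U)=f_u(\gen U)$. We need three properties.

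\begin{enumerate}
\item[(P1)] Each $f_u$ is a polymatroid, and $\log o(i\mid U)\le u\log Q+f_u(i\mid U)$.
\item[(P2)] Either $f_u(i\mid U)\ge1$, or $f_{u'}(i\mid U)=0$ for all $u'\ge u$.
\item[(P3)] $\sum_uQ^uf_u(G)\le8d^*(G)$.
\end{enumerate}

Properties (P1) and (P2) are clear when $Q^u\ge n_r$. Otherwise, adding $i$ to $U$ multiplies $|a\gen U|$ by the order of $ag_i$ modulo $a\gen U$. This order is at least $o(i\mid U)/a$, and it passes to a divisor when $U$ grows. The same holds for $a'$, which proves (P1). If this order exceeds $1$, the length term increases by at least $1$. If it equals $1$, the same is true for every multiple of $a$. This proves (P2).

For (P3), note that $aG\cong\bigoplus_{n_i>Q^u}C_{n_i/a}$, and similarly for $a'$. Since $a'/a$ is prime, $\ell(C_{n_i/a})\le1+\log_2(n_i/Q^u)$. Therefore
\[
f_u(G)\le\sum_{n_i>Q^u}\Bigl(1+\frac52\log\frac{n_i}{Q^u}\Bigr).
\]
Comparing each term with the integral over $[Q^{u-1},Q^u]$ gives
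\[
\sum_uQ^uf_u(G)\le\frac Q{Q-1}\sum_i\int_0^{n_i}\Bigl(1+\frac52\log\frac{n_i}x\Bigr)dx\le4\sum_in_i\le8d^*(G).
\]

Let $\psi=\kappa\sum_uQ^uf_u$. Since $f_0(K)=\log|K|+\ell(K)$, the function $\psi$ increases by at least $\kappa$ along strict inclusions. Also $(1+2/\kappa)\psi(G)\le C\,d^*(G)$. By Lemma~\ref{reduce}, it remains to show that every $\psi$-robust sequence is full. Suppose that $T$ is $\psi$-robust and not full.

\subsection*{The random sets}

Take $\sigma$ from Lemma~\ref{order}, and put $\gamma_u=\E f_u^\sigma$. Then
\begin{equation}\label{gam}
\sum_uQ^u\gamma_u(i)\le1/\kappa\qquad\text{for all }i\in T.
\end{equation}
For $s\ge1$ define
\[
\beta_s=100\sum_{u\ge s-1}512^{\,u-s+1}\gamma_u.
\]
Let $R_s$ contain each $i$ independently with probability $\min(1,\beta_s(i))$. Put
\[
\bB_s=R_s\cup\supp f_s^\sigma,\qquad W_s=7Q^s.
\]
For large $s$ we have $\beta_s=0$ and $\bB_s=\emptyset$, so only finitely many of these sets are needed. Finally put $\bB_0=T$, $W_0=2.9$ and $c=0$.

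By (P2), $\Pr(i\in\supp f_s^\sigma)\le\gamma_s(i)$. Since $Q=2\cdot512$, inequality \eqref{gam} gives $\sum_{s\ge1}Q^s\beta_s(i)\le200Q/\kappa$. Thus
\[
\sum_{s\ge1}W_s\Pr(i\in\bB_s)\le\frac{7(200Q+1)}\kappa<0.1.
\]
So \eqref{budget} holds, and Proposition~\ref{crit} supplies a matroid $\rho$.

\subsection*{Choosing a scale}

Put $F_0=T$. For $j\ge1$, let $F_j$ minimize $\rho(F)-\beta_j(F)$ over $F\subseteq F_{j-1}$. Write $d_j=\rho(F_j)$. Comparing $F_{j+1}$ with $F_j$ gives
\begin{equation}\label{layer}
\beta_{j+1}(F_j\setminus F_{j+1})\le d_j\qquad(j\ge0).
\end{equation}
Comparing $F_j$ with its subsets and applying Lemma~\ref{sample} gives
\begin{equation}\label{half}
\E\rho(\bB_j\cap F_j)\ge d_j/2\qquad(j\ge1).
\end{equation}
We have $d_0>0$, and $d_j=0$ once $\beta_j=0$. Choose $s\ge0$ maximizing $256^sd_s$, and put $d=d_s>0$. Then
\begin{equation}\label{decay}
d_j\le256^{\,s-j}d\qquad\text{for all }j\ge0.
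\end{equation}

\subsection*{The contradiction}

Order $T$ so that every $F_j$ is an initial segment. This order is deterministic and unrelated to $\sigma$. Put $U=\bB_s\cap F_s$ and $I=I(U)$. No $i\in I$ is a loop, so each lies in $F_u\setminus F_{u+1}$ for a unique $u\ge s$. By (P1),
\begin{equation}\label{two}
\log o(i\mid U_{<i})-s\log Q\le(u-s)\log Q+f_u(i\mid U_{<i}).
\end{equation}
Sum this over $i\in I$. By \eqref{decay}, the first terms on the right contribute
\[
\log Q\sum_{u>s}|I\cap F_u|\le\frac{\log Q}{255}\,d<0.028\,d.
\]

For fixed $u\ge s$, the second terms contribute at most
\[
f_u(U\cap F_u)-f_u(U\cap F_{u+1})\le f_u(T)-f_u(\bB_s\cap F_{u+1})\le f_u^\sigma(T\setminus F_{u+1}).
\]
Here \eqref{span} applies because $\bB_s\supseteq\supp f_u^\sigma$, by (P2). Take expectations and sum over $u$. The definition of $\beta_{j+1}$, together with \eqref{layer} and \eqref{decay}, gives
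\begin{align*}
\sum_{u\ge s}\gamma_u(T\setminus F_{u+1})
&=\sum_{j\ge0}\ \sum_{u\ge\max(j,s)}\gamma_u(F_j\setminus F_{j+1})\\
&\le\frac1{100}\sum_{j\ge0}512^{-\max(s-j,0)}d_j
\le\frac d{100}\Bigl(2+\frac1{255}\Bigr)<0.021\,d.
\end{align*}
Thus \eqref{two} yields $\E\bigl[\log q(U)-\rho(U)\,s\log Q\bigr]\le0.05\,d$.

Now (A), with $F=F_s$ and $\tau=eQ^s$, gives
\[
d\ge\frac{W_s}{eQ^s}\bigl(\E\rho(U)-0.05\,d\bigr).
\]
If $s=0$, then $\rho(U)=d$, and the right side is $2.755\,d/e>d$. If $s\ge1$, then by \eqref{half} the right side is at least $3.15\,d/e>d$. Both cases are impossible, and Theorem~\ref{t1} follows.\qed

\section{Proof of Theorem \ref{t2}}\label{s6}

Throughout this section $n$ exceeds an absolute constant. Put
\[
\lambda=\log n,\qquad\varepsilon=\frac{7\log\lambda}\lambda,\qquad\gamma=\frac\lambda{(1+\varepsilon)n}.
\]
Let $f(K)=\log|K|$ and $\psi=f/\gamma$. Along strict inclusions, $\psi$ increases by at least $a=(\log2)/\gamma$. For large $n$ we have $(1+2/a)(1+\varepsilon)\le1+\varepsilon_n$. So by Lemma~\ref{reduce} it again suffices to show that every $\psi$-robust sequence is full. Suppose that $T$ is $\psi$-robust and not full.

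Lemma~\ref{order} gives a random order with $\E f^\sigma(i)\le\gamma$. Nonzero increments of $f$ are at least $\log2$, so $\Pr(i\in\supp f^\sigma)\le2\lambda/n$. Let $R$ contain each $i$ independently with probability $\lambda^5/n$. Put
\[
\bB_1=R\cup\supp f^\sigma,\qquad W_0=2+\frac4\lambda,\qquad W_1=\frac n{\lambda^6},\qquad c=\frac{1-7/\lambda}n.
\]
Since $W_1\Pr(i\in\bB_1)\le2/\lambda$, condition \eqref{budget} holds. Take the matroid from Proposition~\ref{crit}, and put $N=|T\setminus L|>0$.

Robustness gives $\log[\gen T:\gen L]\le\gamma N$. Apply (B) with $\delta=1/\lambda$. As $W_0(1-\delta)/2\ge1+\delta/2$ and $W_0\le3$, we get
\[
\rho(T)\le6\lambda^3N/n.
\]
Let $\beta=\lambda^4/n$, and let $F\subseteq T$ minimize $\rho(F)-\beta|F|$. Then $F\supseteq L$ and $|T\setminus F|\le\rho(T)/\beta\le6N/\lambda$. So (C) gives
\begin{equation}\label{low}
\rho(F)\ge(1-13/\lambda)\,N/n.
\end{equation}

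Order $T$ with the loops first, and put $U=\bB_1\cap F$. Lemma~\ref{sample}, with $\theta=\lambda$, gives $\E\rho(U)\ge\frac\lambda{1+\lambda}\rho(F)$. By \eqref{span},
\[
\log q(U)\le f(T)-f(\bB_1\cap L)\le f^\sigma(T\setminus L),
\]
so $\E\log q(U)\le\gamma N$. Now (A), with $j=1$ and $\tau=W_1$, gives
\[
\rho(F)\ge\frac\lambda{1+\lambda}(\lambda-6\log\lambda)\,\rho(F)-\gamma N.
\]
Hence $(\lambda-6\log\lambda-2)\rho(F)\le\gamma N$. With \eqref{low} this yields
\[
\Bigl(1-\frac{13}\lambda\Bigr)\Bigl(1-\frac{6\log\lambda+2}\lambda\Bigr)\Bigl(1+\frac{7\log\lambda}\lambda\Bigr)\le1,
\]
which is false for large $\lambda$. This proves Theorem~\ref{t2}.\qed

\section{Additive bases and weighted constants}\label{s7}

\begin{proof}[Proof of Theorem \ref{t3}]
Let $K$ be maximal among the subgroups such that every element of $K$ is a subset sum of the terms lying in $K$. The zero subgroup has this property. Suppose $K\ne G$, and consider the images in $G/K$ of the terms outside $K$.

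Apply Lemma~\ref{reduce} to $G/K$, with the potential of Section~\ref{s5} in case (i) and that of Section~\ref{s6} in case (ii). It gives a nonempty full subsequence of these images, which generates a subgroup $K'/K\ne0$. The corresponding terms lie in $K'\setminus K$, and their subset sums meet every coset of $K$ in $K'$. Adding subset sums of the terms in $K$ gives all of $K'$. This contradicts maximality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c4}]
If $G/K$ has rank $s$, each generating set of $G$ has at least $s$ elements outside $K$. Also $d^*(G/K)\le(n-1)s$ and $\log_n[G:K]\le s$. Apply Theorem~\ref{t3}.
\end{proof}

Theorem~\ref{t1} also determines the order of magnitude of the weighted constant for interval weights, in every group.

\begin{cor}
Let $1\le t<n_r$ and $A=\{1,\dots,t\}$. Then
\[
\frac12\sum_{n_i>t}\frac{n_i}t\ \le\ D_A(G)\ \le\ (2C+1)\sum_{n_i>t}\frac{n_i}t.
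\]
\end{cor}

\begin{proof}
For the lower bound, take $\lceil n_i/t\rceil-1$ copies of the $i$th generator. For the upper bound, let $a$ be the largest of $1,n_1,\dots,n_r$ that is at most $t$, and put $b=\lfloor t/a\rfloor\ge t/(2a)$. Given $\lceil D(aG)/b\rceil$ terms $g_i$, form a sequence with $b$ copies of each $ag_i$. It has a nonempty zero-sum subsequence, which is an $A$-weighted zero sum of the $g_i$. Finally, $D(aG)\le C\sum_{n_i>t}n_i/a$ by Theorem~\ref{t1}.
\end{proof}

\noindent\textbf{Remark.} Let $f^{(D)}(p,k)$ be the least $|A|$ with $D_A(C_p)\le k$. Balachandran and Mazumdar suggested that $f^{(D)}(p,k)=(1+o(1))p^{1/k}$ \cite{BM}, and later established the order $p^{1/k}$ \cite{BM2}. The suggested constant is wrong for every $k\ge3$, for a reason independent of the rest of this paper. If $D_A(C_p)\le k$, the nonzero vectors of $(A\cup\{0\})^k$ give a subset of $\mathrm{PG}(k-1,p)$ meeting every hyperplane. For odd $p$, such a set either has at least $3(p+1)/2$ points or contains a line \cite{Bl,He}. On a line, the ratio of some two coordinates takes every nonzero value, which forces $|A|^2\ge p-1$. Hence $f^{(D)}(p,k)\ge(3p/2)^{1/k}-1$ for $k\ge3$ and large $p$.

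\end{document}
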